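\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\lf}{\mathit{lf}}
\newcommand{\VCyc}{\mathcal{VC}\mathit{yc}}
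\newcommand{\germ}[1]{\tfrac{\prod_{#1}}{\bigoplus_{#1}}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{The Bounded Isomorphism Conjecture\\ for Spaces of Bounded Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph*{Abstract}
We prove the bounded isomorphism conjecture in algebraic $K$-theory for every metric space of bounded geometry and all additive coefficient categories. For box spaces this removes the Farrell--Jones hypothesis from a theorem of Zeggel. Without bounded geometry the conjecture is false. The same method proves the $K$-theoretic Farrell--Jones conjecture with coefficients for all linear groups and for $\Out(F_n)$, and it proves it rationally for all residually finite groups.

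\tableofcontents

\section{Introduction}

Let $\cA$ be an additive category. For a group $G$ acting on $\cA$, the Farrell--Jones conjecture asserts the bijectivity of
\begin{equation}\label{eq:FJ}
H^G_*(E_{\VCyc}G;\cA)\longrightarrow K_*(\cA[G]).
\end{equation}
For a metric space $X$ with Rips complexes $P_d(X)$, the \emph{bounded isomorphism conjecture} \cite[Conjecture 3.5]{Z1} asserts the bijectivity of
\begin{equation}\label{eq:coarse}
\colim_{d\geq0}H^{\lf}_*\big(P_d(X);\cA\big)\longrightarrow K_*\big(\cC^{\lf}(X;\cA)\big).
\end{equation}

Ramras, Tessera and Yu \cite{RTY} proved the second conjecture for spaces of bounded geometry and finite decomposition complexity. Zeggel reached certain expanders. He showed that \eqref{eq:coarse} is bijective for a box space of a residually finite group $G$ if and only if \eqref{eq:FJ} is bijective for a particular coefficient category, and he conjectured that this is always the case \cite[Theorem 5.4 and Conjecture 5.1]{Z1}. Later he treated graphs of bounded degree and large girth \cite{Z2}.

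The analytic version suggests that some geometric hypothesis should be needed. Expanders obstruct surjectivity in the coarse Baum--Connes conjecture \cite{HLS}, and recent preprints give spaces of bounded geometry for which injectivity fails, even in the maximal version \cite{OA1,OA2}. We show that the algebraic conjecture needs nothing beyond bounded geometry.

\subsection{Results}

A metric space has \emph{bounded geometry} if, for every $R$, its balls of radius $R$ have uniformly bounded finite cardinality.

\begin{maintheorem}\label{thm:A}
The map \eqref{eq:coarse} is an isomorphism in all degrees, for every metric space $X$ of bounded geometry and every additive category $\cA$. In particular, this holds for every box space of every finitely generated residually finite group.
\end{maintheorem}

In \cite{Z1} the conjecture is stated for all locally compact spaces. In that generality it fails.

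\begin{maintheorem}\label{thm:B}
There is a coarse disjoint union $X$ of finite graphs of unbounded degree such that \eqref{eq:coarse} is not surjective in degree $0$ when $\cA$ is the category of finite-dimensional $\F_2$-vector spaces.
\end{maintheorem}

The proof of Theorem \ref{thm:A} uses no case of the Farrell--Jones conjecture, and its equivariant form yields new cases.

\begin{maintheorem}\label{thm:C}
Let $G$ be a group acting on an additive category $\cA$.
\begin{enumerate}
\item If $G$ is residually finite, then \eqref{eq:FJ} is an isomorphism after tensoring with $\Q$.
\item If $G\subseteq GL_n(k)$ for some field $k$, then \eqref{eq:FJ} is an isomorphism.
\item If $G$ is virtually residually $p$ for two different primes $p$, then \eqref{eq:FJ} is an isomorphism. This applies to $\Out(F_n)$.
\end{enumerate}
\end{maintheorem}

Linear groups, $\Out(F_n)$ and residually finite groups all appear in the list of open cases in \cite{L}. The known linear cases include $GL_n(\Q)$ and $GL_n(\F_q(t))$ \cite{Ru}. We do not obtain the integral statement for all residually finite groups, and we do not treat $L$-theory.

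\subsection{Outline}

Section \ref{sec:basics} introduces an obstruction category that serves both conjectures. Section \ref{sec:paths} contains the geometric step. To each path of bounded speed in a graph of bounded degree we assign two averages of its recent positions, such that at any time one of them is almost at rest. In Section \ref{sec:algebra} we prove two vanishing criteria for $K$-theory. In Section \ref{sec:main} we transfer the obstruction to a space of paths, apply these criteria and obtain Theorem \ref{thm:A}. Sections \ref{sec:rf} and \ref{sec:hamming} prove Theorems \ref{thm:C} and \ref{thm:B}.

Several ideas come from earlier work. Transferring to a flow is the strategy of Farrell and Jones, as developed in \cite{BLR,BL1,BKW}. Lemma \ref{lem:decomposition} is modelled on the decomposition arguments of \cite{RTY,Ka}, and Section \ref{sec:rf} follows the Farrell--Hsiang method \cite{BL2}. Exponential random shifts of distance functions are used in \cite{MPX}, and sets that are rarely visited by every orbit are a tool of mean dimension theory \cite{LW}. We were led to Lemma \ref{lem:ties} by the proof of the Bass conjecture in \cite{OA3}, which, as we recall it, rests on the vanishing of high-dimensional cycles carried by short paths. No result of that paper is used.

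\section{Basics}\label{sec:basics}

Metrics are denoted by $\rho$, balls are closed, and ``almost all'' means all but finitely many. We identify a graph with its vertex set, equipped with the path metric. We write $\Prob(V)$ for the finitely supported probability measures on a set $V$, with the $\ell^1$-norm.

\subsection{$K$-Theory}

All $K$-theory is non-connective. A dg category with shifts and cones is regarded as a stable $\infty$-category. For an additive category $\cB$, the dg category $\Ch(\cB)$ of bounded complexes has the same $K$-theory as $\cB$. The functor $K$ is additive, commutes with filtered colimits, and turns Verdier quotients into cofibre sequences \cite{BGT}. It also commutes with arbitrary products of small stable $\infty$-categories \cite[Theorem 1.3]{KW}. Hence the category of germs $\germ m\cB_m:=\colim_{m_0}\prod_{m\geq m_0}\cB_m$ of a sequence of stable categories satisfies
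\begin{equation}\label{eq:germs}
K_*\big(\germ m\cB_m\big)\cong\prod\nolimits_mK_*(\cB_m)\Big/\bigoplus\nolimits_mK_*(\cB_m).
\end{equation}

\subsection{The Obstruction Category}

We work in two settings at once. Each consists of a group $G$ acting on $\cA$, a space $X$ of bounded geometry with a free isometric $G$-action, and a $G$-set $V$.
\begin{description}
\item[Coarse setting.] The group is trivial, $X$ is any space of bounded geometry, and $V=X$. After rounding up, we may assume that $\rho$ takes integer values. A subset of $X\times V$ is \emph{admissible} if $\rho$ is bounded on it.
\item[Group setting.] The group is finitely generated and $X=G$ has a left invariant word metric. We fix a family $\cF$ of subgroups that is closed under passing to overgroups of finite index, and put $V=\bigsqcup_{H\in\cF}G/H$. A subset of $X\times V$ is \emph{admissible} if it meets only finitely many orbits.
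\end{description}

\begin{definition}
An object of the additive category $\cO$ is a $G$-set $S$ of \emph{indices} with an equivariant map
$$s\mapsto(x_s,z_s,t_s,M_s)\in X\times\Prob(V)\times\N\times\operatorname{Ob}(\cA),$$
such that $s\mapsto(x_s,t_s)$ has finite fibres and $\{(x_s,v)\mid s\in S,\ v\in\supp z_s\}$ is admissible. A morphism is an equivariant matrix $(\varphi^s_{s'}\colon M_s\to M_{s'})$ such that, over all pairs with $\varphi^s_{s'}\neq0$,
\begin{enumerate}
\item $\rho(x_s,x_{s'})$ and $|t_s-t_{s'}|$ are bounded, and
\item $\|z_s-z_{s'}\|\to0$ uniformly as $t_s\to\infty$.
\end{enumerate}
The supremum of $\rho(x_s,x_{s'})$ over these pairs is the \emph{propagation} of $\varphi$.
\end{definition}

\begin{lemma}\label{lem:obstruction}
In the coarse setting, $K_*(\cO)$ is the third term in a long exact sequence containing \eqref{eq:coarse}. In the group setting, the same holds for $H^G_*(E_\cF G;\cA)\to K_*(\cA[G])$.
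\end{lemma}

\begin{proof}
In the coarse setting each $P_d(X)$ is finite-dimensional, so its path metric is uniformly equivalent to the $\ell^1$-metric. Forgetting the $x_s$ is therefore an equivalence from $\cO$ to $\colim_d\cO^{\lf}(P_d(X);\cA)$. This is the third term in \cite[Section 3]{Z1}.

In the group setting the full simplex $\Prob(V)$, with the weak topology, is a model for $E_\cF G$. The third term is the $K$-theory of the category in \cite[Section 3.3]{BLR}. Up to equivalence, that category is defined like $\cO$, but with equivariant continuous control in place of Condition 2. The two conditions agree in the presence of the others. Indeed, all pairs $(z_s,z_{s'})$ occurring in a given matrix lie in translates of one finite simplex $\Sigma$. So continuous control implies Condition 2 by compactness of $\Sigma$. Conversely, a small $\ell^1$-ball around a point $e$ meets only those translates of $\Sigma$ that contain $e$, and there are finitely many of these modulo $G_e$. Thus every $G_e$-invariant neighbourhood of $e$ contains the intersection of $G\Sigma$ with an $\ell^1$-ball around $e$, and Condition 2 implies continuous control.
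\end{proof}

\section{Paths in Graphs of Bounded Degree}\label{sec:paths}

Fix integers $r\geq1$ and $\Delta\geq2$.

\begin{definition}
Let $Y$ be a graph or a space with an integer-valued metric. Let $\Omega(Y)$ be the set of right continuous step functions $w\colon\R\to Y$ whose jumps have total size at most $r$ in every open interval of length one. It carries the flow $(\phi_tw)(s)=w(s+t)$. A map $f$ from $\Omega(Y)$ to a normed space is \emph{$C$-regular} if
$$\|f(w)-f(w')\|\leq C\int_{-C}^C\rho(w(t),w'(t))\,dt\qquad\text{for all }w,w'.$$
\end{definition}

Note that $\rho(w(s),w(t))\leq r\lceil|s-t|\rceil$. The aim of this section is the following result. It is essential that $R$ does not depend on $\varepsilon$.

\begin{theorem}\label{thm:averages}
For every integer $n\geq1$ there is an integer $R$, and then for every $\varepsilon>0$ there is a $C$, with the following property. Every graph $\Gamma$ with degrees less than $\Delta$ admits $C$-regular maps $c_0,c_1\colon\Omega(\Gamma)\to\Prob(\Gamma)$ such that, for every $w$,
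\begin{enumerate}
\item $c_0(w)$ and $c_1(w)$ are supported in $B_R(w(0))$, and
\item there is $i\in\{0,1\}$ with $\|c_i(\phi_tw)-c_i(w)\|\leq\varepsilon$ for all $|t|\leq n$.
\end{enumerate}
\end{theorem}

Components can be treated separately, so let $\Gamma$ be connected. Its balls of integer radius $j$ have at most $\Delta^j$ vertices. Below, \emph{regular} means $C$-regular for a constant that depends only on the numerical parameters, and not on $\Gamma$ or on a vertex. Regularity is preserved by Lipschitz operations, bounded time shifts, maxima, minima and integration over bounded intervals. Regular functions are continuous along flow lines.

\subsection{Breaking Ties}

Let $\ell$ be a positive integer. Put $\beta=13\log\Delta$ and $\Lambda=\beta r\ell$. Given weights $\xi_v\geq0$ on the vertices, define
$$f_v(w)=\xi_v-\frac\beta\ell\int_0^\ell\rho(v,w(s))\,ds,\qquad Y_v(w)=\max_{0\leq t\leq\ell}f_v(\phi_tw).$$
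The formula for $Y_v$ makes sense for any step function on $[0,2\ell)$.

\begin{lemma}\label{lem:ties}
For every $\delta>0$ there is $\ell=\ell(\delta,r,\Delta)$ for which weights $\xi_v\in[0,\Lambda]$ can be chosen such that, for every $w\in\Omega(\Gamma)$, fewer than $\delta\ell$ vertices $v$ satisfy
\begin{equation}\label{eq:nearwinner}
Y_v(w)\geq\max_uY_u(w)-\ell^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $k=\lceil\delta\ell/2\rceil$, $\eta=34\beta r\ell^{-1/2}$ and $b=2\beta r+2$. A \emph{lattice path} is a function $w'\colon[0,2\ell)\to\Gamma$ that is constant on each $[i,i+1)$, $i\in\Z$, and has jumps of size at most $2r$. At most $\Delta^{4r\ell}$ lattice paths start at a given vertex.

\emph{Choice of the weights.} Let the $\xi_v$ be independent exponential random variables of mean one. For a vertex $x$ put $B=B_{6r\ell}(x)$. Let $E_x$ be the event that $\xi_x>\Lambda$, or that there are a lattice path $w'$ starting at $x$ and a set $S\subseteq B$ of size $k$ with
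\begin{equation}\label{eq:bad}
|Y_v(w')-Y_{v'}(w')|<\eta,\qquad Y_u(w')<Y_v(w')+b\qquad(v,v'\in S,\ u\in B).
\end{equation}

Fix $w'$. The numbers $Y_u(w')$, $u\in B$, are independent exponential variables shifted by constants. Adding $b$ to the weights in $S$ multiplies the joint density by $e^{-bk}$. It carries \eqref{eq:bad} into the event that the $k$ largest of these numbers are those indexed by $S$ and lie within $\eta$ of each other. The latter events are disjoint for different $S$, and their union has probability at most $\eta^{k-1}$. To see this, condition on the $k$-th largest value $y$ and on the set of the $k-1$ vertices with larger value. These $k-1$ values remain independent, and by memorylessness each lies below $y+\eta$ with probability at most $\eta$. Hence $E_x$ has probability at most
$$P:=\Delta^{-13r\ell}+\Delta^{4r\ell}e^{bk}\eta^{k-1}.$$
The logarithm of the second summand is $-\frac\delta4\ell\log\ell+O(\ell)$. So we can choose $\ell$ with $eP\Delta^{12r\ell}\leq1$.

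The event $E_x$ is independent of the collection of all $E_y$ with $\rho(x,y)>12r\ell$. By the Lov\'asz local lemma \cite[Corollary 5.1.2]{AS}, any finite number of the $E_x$ can be avoided. Exhaust $\Gamma$ by finite sets and pass to a pointwise convergent subsequence of the resulting weights. Each $E_x$ is an open condition on finitely many weights, so the limit avoids all $E_x$.

\emph{Rounding a path.} Suppose that, for these weights and some $w$, at least $\delta\ell$ vertices satisfy \eqref{eq:nearwinner}. Choose $t_i\in[i,i+1)$ independently and uniformly, and let $w'$ be equal to $w(t_i)$ on $[i,i+1)$. This is a lattice path, and it is pointwise within $r$ of $w$. Hence $|Y_u(w)-Y_u(w')|\leq\beta r$ for all $u$.

For a single vertex $v$ the error is usually much smaller. At integer times,
$$D_v(t)=\int_0^t\big(\rho(v,w'(s))-\rho(v,w(s))\big)\,ds$$
is a sum of independent centred variables bounded by $r$. By Doob's inequality, $\sup_{t\leq2\ell}|D_v(t)|$ has expectation at most $2r\sqrt{2\ell}+r\leq4r\sqrt\ell$. Thus, with probability at least $\frac12$,
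$$|Y_v(w)-Y_v(w')|\leq\frac{2\beta}{\ell}\sup_{t\leq2\ell}|D_v(t)|\leq16\beta r\ell^{-1/2}.$$
So for some $w'$ this estimate holds on a set $S$ of $k$ vertices satisfying \eqref{eq:nearwinner}. Then both inequalities in \eqref{eq:bad} hold.

Finally, put $x=w'(0)$. On $[0,2\ell]$ the path $w$ stays within $2r\ell$ of $x$. Therefore $Y_x(w)\geq-2\Lambda$ and $Y_v(w)\leq3\Lambda-\beta\rho(v,x)$, and \eqref{eq:nearwinner} gives $S\subseteq B_{6r\ell}(x)$. So $E_x$ occurs, a contradiction.
\end{proof}

\begin{lemma}\label{lem:theta}
For every $\delta>0$ there are arbitrarily large integers $L$, independent of $\Gamma$, and regular functions $\theta_v\colon\Omega(\Gamma)\to[0,1]$, $v\in\Gamma$, such that for every $w$
\begin{enumerate}
\item $\theta_v(w)>0$ implies $\rho(v,w(0))\leq4rL$,
\item $\theta_v(\phi_tw)=1$ for some $v$ and some $|t|\leq L$, and
\item at most $\delta L$ vertices $v$ have $\theta_v(\phi_tw)>0$ for some $t\in[0,L]$.
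\end{enumerate}
\end{lemma}

\begin{proof}
Take $\ell$ and the weights from Lemma \ref{lem:ties}. The function $f=\max_vf_v$ takes values in $[-\Lambda,\Lambda]$. Put $f^*(w)=\max_{|t|\leq\ell}f(\phi_tw)$ and
$$\theta_v=\chi\big(\sqrt\ell\,(f^*-f_v)\big),$$
where $\chi$ is $1$ on $[0,\frac12]$, is $0$ on $[1,\infty)$, and is linear in between. Let $L$ be a multiple of $\ell$ with $L>4\Lambda\ell^{3/2}$.

If $\theta_v(w)>0$, then $-\Lambda-1<f_v(w)\leq2\Lambda-\beta\rho(v,w(0))$. This gives Property 1. If no $\theta_v$ equals $1$ at some time, then within time $\ell$ of it the function $f$ takes a value that is larger by $\frac12\ell^{-1/2}$. This can be repeated at most $4\Lambda\sqrt\ell$ times, which gives Property 2. If $\theta_v(\phi_tw)>0$ for some $t\in[0,\ell]$, then $v$ satisfies \eqref{eq:nearwinner}, because $f^*(\phi_tw)\geq\max_uY_u(w)$. Cutting $[0,L]$ into intervals of length $\ell$ gives Property 3.
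\end{proof}

\subsection{Markers}

We now mark certain times along each path. There are long gaps between the marks, but a path cannot travel far without being marked.

\begin{lemma}\label{lem:markers}
For every $n'\geq5$ there is an integer $L$, independent of $\Gamma$, such that for every $T>0$ there is a regular function $a\colon\Omega(\Gamma)\to[0,1]$ with the following properties for every $w$.
\begin{enumerate}
\item If $0\leq t_1-t_0\leq T$ and $\rho(w(t_0),w(t_1))>22rL$, then $\int_{t_0}^{t_1}a(\phi_tw)\,dt\geq1$.
\item Every closed interval of length $L$ contains one of length $n'$ on which $a(\phi_tw)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:theta} with $\delta=1/(50n')$ and $L\geq n'$. Define
\begin{gather*}
M_v(w)=\max_{|t|\leq L}\theta_v(\phi_tw),\qquad N_{v,s}(w)=\min\Big\{1,\ 2\min_{-s\leq t\leq0}M_v(\phi_tw)\Big\},\\
y_v=\int_0^TN_{v,s}\,ds,\\
a_v=\max\big\{0,\ \min\{2M_v-1,\ 1-2N_{v,T},\ 1-\dist(y_v,L\Z)\}\big\},
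\end{gather*}
and $a=\max_va_v$. Roughly, $y_v$ is the time since $M_v$ last vanished. We fix $w$ and regard all these as functions of time along its flow line.

If $M_v>\frac12$ on $[t,t+h]$, then $N_{v,s+h}(t+h)=N_{v,s}(t)$ for $s\geq0$, and $N_{v,s}(t+h)=1$ for $s\leq h$. Hence, on every component of $\{M_v>\frac12\}$,
\begin{equation}\label{eq:clock}
N_{v,T}\text{ is non-decreasing}\qquad\text{and}\qquad y_v'=1-N_{v,T}.
\end{equation}

For Property 1, choose $t\in[t_0,t_1]$ such that $w(t)$ has distance more than $10rL$ from both $w(t_0)$ and $w(t_1)$. By Lemma \ref{lem:theta}, some $M_v$ equals $1$ on an interval $J\ni t$ of length $2L$. Since $M_v$ is positive only when the path is within $5rL$ of $v$, it vanishes at $t_0$ and $t_1$. So $J\subseteq(t_0,t_1)$, and on $J$ we have $N_{v,T}=0$ and $y_v'=1$. It follows that $\int_Ja_v=2$.

For Property 2, let $I$ be an interval of length $L$. At most $3\delta L$ of the functions $M_v$ are non-zero somewhere on $I$. The components of $\{M_v>\frac12\}$ have length at least $2L$, so at most two of them meet $I$. By \eqref{eq:clock}, the part of such a component that lies in $I$ and has $N_{v,T}<\frac12$ is an interval on which $\frac12\leq y_v'\leq1$. There $y_v$ comes within distance less than $1$ of at most two multiples of $L$, each for a time at most $4$.

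So $I\cap\{a>0\}$ is covered by at most $12\delta L$ intervals of length $4$. Among $\lfloor L/n'\rfloor$ consecutive subintervals of $I$ of length $n'$, these meet at most $24\delta L<\lfloor L/n'\rfloor$.
\end{proof}

\subsection{The Two Averages}

\begin{proof}[Proof of Theorem \ref{thm:averages}]
Take $L$ from Lemma \ref{lem:markers} for $n'=4n+1$, and put $R=22rL$. Given $\varepsilon\leq1$, put $\kappa=\varepsilon/(4n)$ and let $a$ be the function for $T=1/\kappa$. Define
$$\psi_0=a,\qquad\psi_1(w)=\max\Big\{0,\ 1-\kappa^{-1}\max_{|t|\leq2n}a(\phi_tw)\Big\}.$$
Both functions have Property 1 of Lemma \ref{lem:markers}. For $\psi_1$ this holds because travelling further than $R$ takes time more than $L$, and $\psi_1=1$ on the middle unit interval of a gap of length $4n+1$. Moreover, for every $w$ there is an $i$ with
\begin{equation}\label{eq:rest}
\psi_i(\phi_tw)\leq\kappa\qquad\text{for all }|t|\leq n.
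\end{equation}
Indeed, if this fails for $i=0$, then $\psi_1(\phi_tw)=0$ for all $|t|\leq n$.

Let $\mu_{i,w}$ be the measure $(\psi_i(\phi_tw)+\kappa)\,dt$ on $\R$. There is a unique $h\in(0,T]$ such that $[-h,0]$ has mass one. Define
$$c_i(w)=w_*\big(\mu_{i,w}|_{[-h,0]}\big).$$
The integral of $\psi_i(\phi_tw)$ over $[-h,0]$ is less than one, so $c_i(w)$ is supported in $B_R(w(0))$. The measure $c_i(\phi_tw)$ is obtained in the same way from $w$, $\mu_{i,w}$ and the interval of mass one ending at $t$. If \eqref{eq:rest} holds and $|t|\leq n$, the symmetric difference of the two intervals has mass at most $4\kappa n=\varepsilon$.

Finally, comparing first the densities and then the paths gives
$$\|c_i(w)-c_i(w')\|\leq2\int_{-T}^0|\psi_i(\phi_tw)-\psi_i(\phi_tw')|\,dt+4\int_{-T}^0\rho(w(t),w'(t))\,dt.$$
So $c_i$ is regular.
\end{proof}

\section{Labelled Chain Complexes}\label{sec:algebra}

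We return to the two settings of Section \ref{sec:basics}. The transfer will produce sequences of chain complexes whose lengths tend to infinity. In order to cut such complexes into pieces, we impose control on all iterated faces.

\subsection{The Categories}

A \emph{graph over $X$} is a graph with a $G$-action and an equivariant map $p$ from its vertices to $X$. Subgraphs are always induced and $G$-invariant, and carry their own path metrics. Let $W=(W_m)_m$ be a sequence of graphs over $X$.

\begin{definition}
A \emph{labelled complex} over $W_m$ is a complex in $\Ch(\cO)$ together with an equivariant map $s\mapsto\lambda_s\in W_m$ on its indices, such that $\rho(x_s,p(\lambda_s))$ is bounded.

An index $s'$ is a \emph{face} of $s$ if it can be reached from $s$ by a possibly empty chain of non-zero entries of the differential. The complex is \emph{$c$-small} if $\rho(\lambda_s,\lambda_{s'})\leq c$ whenever $s'$ is a face of $s$. A graded map $\varphi$ is \emph{$c$-controlled} if $\rho(\lambda_s,\lambda_{s'})\leq c$ whenever $\varphi^s_{s'}\neq0$.

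The objects of the dg category $\cL(W)$ are the germs, as $m\to\infty$, of sequences of labelled complexes that are $c$-small for a common $c$. Its morphism complexes consist of the germs of sequences of graded maps that are $c$-controlled for a common $c$.
\end{definition}

Only the constant $c$ has to be uniform in $m$. The category is closed under shifts and cones, since a chain of entries in the cone of $\varphi$ uses at most one entry of $\varphi$. Forgetting the labels gives a functor $\cL(W)\to\germ m\Ch(\cO)$.

\begin{definition}
The sequence $W$ is \emph{$K$-trivial} if $K_*(\cL(W'))=0$ for every sequence of subgraphs $W'_m\subseteq W_m$.
\end{definition}

\subsection{Two Vanishing Criteria}

\begin{lemma}\label{lem:swindle}
Suppose that, for almost all $m$, there is an equivariant map $v\colon W_m\to V$ which is constant on components and for which $\{(p(\lambda),v(\lambda))\mid\lambda\in W_m\}$ is admissible. Then $W$ is $K$-trivial.
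\end{lemma}

\begin{proof}
The hypothesis passes to subgraphs, so it suffices to find an Eilenberg swindle $\Phi$ on $\cL(W)$. Replace each index $s$ by indices $(s,j)$, $j\geq0$, with the same $x_s$, $M_s$ and $\lambda_s$, and with
$$t_{s,j}=t_s+j,\qquad z_{s,j}=\nu_{s,j}z_s+(1-\nu_{s,j})v(\lambda_s),\qquad\nu_{s,j}=\frac{t_s+1}{t_s+j+1}.$$
Differentials and morphisms act diagonally in $j$. If a non-zero entry joins $s$ and $s'$, then $v(\lambda_s)=v(\lambda_{s'})$, and so
$$\|z_{s,j}-z_{s',j}\|\leq\frac{(t_s+1)\|z_s-z_{s'}\|+2|t_s-t_{s'}|}{t_s+j+1}.$$
For each $m$ this tends to zero uniformly as $t_s+j\to\infty$. Thus $\Phi$ is a dg endofunctor. Since $\|z_{s,j}-z_{s,j+1}\|\leq2/(t_s+j+1)$, the shift in $j$ gives a natural isomorphism $\mathrm{id}\oplus\Phi\cong\Phi$.
\end{proof}

\begin{lemma}\label{lem:decomposition}
Fix $k$. Suppose that for every $n$ there are $K$-trivial sequences of subgraphs $U^{n,1},\dots,U^{n,k}$ of $W$ such that, for almost all $m$, every ball of radius $n$ in $W_m$ lies in some $U^{n,i}_m$. Then $W$ is $K$-trivial.
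\end{lemma}

\begin{proof}
Again the hypothesis passes to subgraphs, so we only need $K_*(\cL(W))=0$. Let $\cE\subseteq\germ n\cL(W)$ consist of the objects and morphisms for which $c$ can be chosen independently of $n$ as well. The diagonal functor factors as
$$\cL(W)\longrightarrow\cE\xrightarrow{\ \iota\ }\germ n\cL(W),$$
and it is injective on $K_*$ by \eqref{eq:germs}. We show that $\iota$ induces zero.

Consider families $(A^n_m)_{n,m}$ of invariant subsets $A^n_m\subseteq W_m$. An \emph{ideal} is a non-empty collection of such families that is closed under subsets, finite unions, and $c$-neighbourhoods for constants $c$. Ideals form a distributive lattice under intersection and the operation $\vee$ of taking unions of members. Let $\cE(\fa)\subseteq\cE$ be the full subcategory of objects that have a representative with labels in a member of $\fa$.

For ideals $\fa$ and $\fb$, the functor
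$$\cE(\fa)/\cE(\fa\cap\fb)\longrightarrow\cE(\fa\vee\fb)/\cE(\fb)$$
is an equivalence. Indeed, a chain map from an object of $\cE(\fa)$ to an object of $\cE(\fb)$ factors through the subcomplex spanned by all faces of the indices that it hits. By smallness this subcomplex lies in $\cE(\fa\cap\fb)$, so the functor is fully faithful by Verdier's criterion. Now let a complex have labels in $A\cup B$, with $A\in\fa$ and $B\in\fb$. The faces of the indices labelled in $A$ span a subcomplex in $\cE(\fa)$, and the quotient lies in $\cE(\fb)$. So the functor is essentially surjective.

Thus $\fa\mapsto K(\cE(\fa))$ satisfies Mayer--Vietoris. Let $A^{n,i}_m$ be the set of vertices whose $n$-ball lies in $U^{n,i}_m$, and let $\fa_i$ be the ideal generated by $(A^{n,i}_m)_{n,m}$. By hypothesis $\cE(\fa_1\vee\dots\vee\fa_k)=\cE$. Induction on the number of ideals gives
$$K(\cE)\simeq\hocolim_{\emptyset\neq I\subseteq\{1,\dots,k\}}K\Big(\cE\big(\textstyle\bigcap_{i\in I}\fa_i\big)\Big).$$

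Put $U^{n,I}=\bigcap_{i\in I}U^{n,i}$. If a vertex is within $c$ of $A^{n,i}_m$ for every $i\in I$, and $n\geq2c$, then every path of length at most $c$ starting there lies in $U^{n,I}_m$. So $\iota$ maps $\cE(\bigcap_{i\in I}\fa_i)$ into the dg subcategory $\germ n\cL(U^{n,I})$. All functors involved are inclusions, so this is compatible with varying $I$. Hence $K(\iota)$ factors through $\hocolim_IK\big(\germ n\cL(U^{n,I})\big)$, which vanishes by \eqref{eq:germs}.
\end{proof}

\section{The Conjecture for Spaces of Bounded Geometry}\label{sec:main}

A finite $G$-set $T$ defines an endofunctor of $\cO$. It replaces an index set $S$ by $S\times T$ and lets morphisms act diagonally in $T$. We write $\alpha\mapsto T\cdot\alpha$ for the induced map on $K_*(\cO)$.

In the coarse setting let $T_m$ be a point for all $m$. In the group setting let $(T_m)_m$ be any sequence of finite $G$-sets with the following property.
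\begin{itemize}
\item[$(\ast)$] For every $R$, almost all $m$ and all $\tau\in T_m$, the elements of length at most $R$ that fix $\tau$ generate a group in $\cF$.
\end{itemize}

\begin{theorem}\label{thm:vanishing}
For every $\alpha\in K_*(\cO)$ we have $T_m\cdot\alpha=0$ for almost all $m$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:A}]
In the coarse setting Theorem \ref{thm:vanishing} says that $K_*(\cO)=0$. Apply Lemma \ref{lem:obstruction}.
\end{proof}

The rest of this section proves Theorem \ref{thm:vanishing}.

\subsection{Complexes of Paths}

Fix $r\geq1$. For $m\geq2$ let $Z_m\subseteq\Omega(X)$ consist of the paths with no jumps outside $(-m,m)$, with the metric $\int_{-m}^m\rho(w(t),w'(t))\,dt$. For $x\in X$, let $w^x$ be equal to $w$ before time $m$ and equal to $x$ from then on. For $0\leq j\leq r$ put
$$Z_m(x,j)=\{w\in Z_m\mid\text{the jumps of $w^x$ in $(m-1,m]$ have total size at most $j$}\}.$$
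For such $w$ we have $w^x\in\Omega(X)$, and in particular $\rho(w(0),x)\leq rm$. The triangle inequality gives
\begin{equation}\label{eq:inclusion}
Z_m(x,i)\subseteq Z_m(y,j)\qquad\text{if }\rho(x,y)\leq j-i.
\end{equation}
For $w\in Z_m(x,r)$ and $s\geq0$, let $H^x_s(w)\in Z_m$ be the path that agrees with $\phi_sw^x$ on $[-m,m)$. This homotopy starts at the identity and preserves each $Z_m(x,j)$. The map $H^x_1$ takes values in $Z_m(x,0)$, and $H^x_{2m}$ is constant. So all $Z_m(x,j)$ are contractible.

We need small cells. Put $q=4rm^2$. For $w\in Z_m$, let $0<u_1<\dots<u_k<1/q$ be the distinct non-zero residues of its jump times modulo $1/q$. Varying the $u_i$ subject to these inequalities defines an open $k$-cell containing $w$, oriented by the $u_i$. Allowing equalities gives a continuous characteristic map, which sends the boundary to cells of lower dimension.

Two jump times lie in a common open unit interval exactly when they differ by less than $1$. This condition is constant on an open cell, and so is the condition that a jump time exceeds $m-1$. Also, the total jump size in an open interval cannot increase on passing to a limit. So each $Z_m(x,j)$ is a finite CW-complex, and \eqref{eq:inclusion} is an inclusion of subcomplexes. A path has total jump size at most $2mr$, so closed cells have diameter at most $2mr/q=1/(2m)$.

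The homotopy $H^x\colon Z_m(x,j)\times[0,1]\to Z_m(x,j)$ is cellular. Indeed, all jump times of $H^x_s(w)$ are congruent to one of $-s,u_1-s,\dots,u_k-s$. The group $G$ preserves the cells and their orientations, and $gH^x=H^{gx}g$.

\begin{definition}
Let $w_\sigma$ be the barycentre of a cell $\sigma$. The vertices of the graph $W_m$ are the pairs $(\sigma,\tau)$ of a cell of $Z_m$ and a point of $T_m$, and $p(\sigma,\tau)=w_\sigma(0)$. We join $(\sigma,\tau)$ and $(\sigma',\tau)$ by an edge if, possibly after exchanging $\sigma$ and $\sigma'$,
\begin{equation}\label{eq:edge}
\int_{1-m}^{m-1}\rho\big(w_\sigma(t+s),w_{\sigma'}(t)\big)\,dt\leq\frac1m\qquad\text{for some }|s|\leq1.
\end{equation}
\end{definition}

By the bound on diameters, \eqref{eq:edge} holds if $\sigma'\subseteq\overline\sigma$, and also if $\sigma'$ meets $H^x(\overline\sigma\times[0,1])$.

\begin{proposition}\label{prop:trivial}
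The sequence $W=(W_m)_m$ is $K$-trivial.
\end{proposition}

\begin{proof}
Let $\Gamma_m$ be the graph with vertex set $G\backslash(X\times T_m)$ in which distinct vertices $[x,\tau]$ and $[y,\tau]$ are adjacent if $\rho(x,y)\leq r$. By bounded geometry, its degrees are less than some $\Delta$ independent of $m$. A vertex $(\sigma,\tau)$ of $W_m$ determines the path $t\mapsto[w_\sigma(t),\tau]$ in $\Omega(\Gamma_m)$.

\emph{First decomposition.} Fix $n$, and apply Theorem \ref{thm:averages} to $n+1$ to obtain $R$. For each $\varepsilon$ we get a constant $C$ and $G$-invariant maps $c_0,c_1\colon W_m\to\Prob(\Gamma_m)$. Suppose that $(\sigma,\tau)$ and $(\sigma',\tau)$ have distance at most $n+1$, and that $m\geq C+n+3$. Adding up \eqref{eq:edge} gives an $s$ with $|s|\leq n+1$ and
$$\int_{-C}^C\rho\big(w_\sigma(t+s),w_{\sigma'}(t)\big)\,dt\leq\frac{n+1}m.$$
So, for large $m$, on every ball of radius $n+1$ one of the $c_i$ stays within $2\varepsilon$ of its value at the centre. We now let $\varepsilon=\varepsilon_m$ tend to zero so slowly that this holds for almost all $m$. The number $R$ stays fixed.

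Let $U^i_m$ consist of the vertices at which $c_i$ changes by at most $4\varepsilon_m$ along every incident edge. For almost all $m$, every ball of radius $n$ lies in $U^0_m$ or in $U^1_m$. By Lemma \ref{lem:decomposition} it suffices to show that each $U^i$ is $K$-trivial.

\emph{Second decomposition.} Put $N=\Delta^R$. At a vertex of $U^i_m$, let $c^{(1)}\geq c^{(2)}\geq\dots$ be the masses of the atoms of $c_i$, padded with zeros. Then $c^{(1)}\geq1/N$ and $c^{(N+1)}=0$, so $c^{(j)}-c^{(j+1)}\geq1/N^2$ for some $j\leq N$. Let $U^{i,j}_m\subseteq U^i_m$ be the subgraph on which
$$c^{(j)}-c^{(j+1)}\geq\frac1{2N^2}.$$
Since $\varepsilon_m\to0$, for any given radius and almost all $m$, every ball of that radius in $U^i_m$ lies in one of these $N$ subgraphs. By Lemma \ref{lem:decomposition} it suffices to treat $U^{i,j}$.

For large $m$, adjacent vertices of $U^{i,j}_m$ have the same set of $j$ heaviest atoms. So for every component of $U^{i,j}_m$ there is a vertex $\gamma\in\Gamma_m$ with
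\begin{equation}\label{eq:centre}
[w_\sigma(0),\tau]\in B_R(\gamma)\qquad\text{for all $(\sigma,\tau)$ in the component.}
\end{equation}

\emph{The swindle.} In the coarse setting $\gamma$ is a point of $V=X$ within $rR$ of these $w_\sigma(0)$. So Lemma \ref{lem:swindle} applies with $v=\gamma$.

In the group setting $W_m$ has finitely many orbits of vertices, so admissibility is automatic. A map $v$ as in Lemma \ref{lem:swindle} exists once the stabiliser of every component lies in $\cF$. Fix a vertex $(\sigma,\tau)$ of a component, put $x_0=w_\sigma(0)$, and let $g$ stabilise the component. Then $g\tau=\tau$.

The integrand in \eqref{eq:edge} vanishes at some $t\in[0,1]$, so $p$ changes by at most $3r$ along an edge. An edge path from $(\sigma,\tau)$ to $(g\sigma,\tau)$ in the component thus gives points $x_0,x_1,\dots,x_k=gx_0$ with steps of size at most $3r$. By \eqref{eq:centre} there are elements $g_l$ fixing $\tau$ with $\rho(x_l,g_lx_0)\leq2rR$, and we may take $g_0=1$ and $g_k=g$. Now
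$$x_0^{-1}gx_0=\prod_{l=1}^kx_0^{-1}g_{l-1}^{-1}g_lx_0.$$
Each factor fixes $x_0^{-1}\tau$ and has length at most $4rR+3r$. By $(\ast)$, for almost all $m$ the stabiliser is conjugate to a subgroup of a group in $\cF$.
\end{proof}

\subsection{The Transfer}

The inclusions \eqref{eq:inclusion} are strictly functorial if we keep track of the parameter $j$. Let $\cR$ be the additive category of formal finite sums of symbols $M(j)$, where $M\in\cO$ and $j\geq0$ is an integer. For $i\leq j$, a morphism $M(i)\to M'(j)$ is a morphism of $\cO$ of propagation at most $j-i$. For $i>j$ there is only the zero morphism.

Let $\cR_r$ be the full subcategory of sums with all $j\leq r$. Let $\cQ_r$ be the Verdier quotient of $\Ch(\cR_r)$ by the cones of the maps $\mathrm{id}_M\colon M(0)\to M(j)$. Forgetting $j$ induces functors $\cQ_r\to\Ch(\cO)$.

\begin{lemma}\label{lem:rees}
The functor $\colim_r\cQ_r\to\Ch(\cO)$ is an equivalence.
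\end{lemma}

\begin{proof}
The colimit is $\Ch(\cR)/\mathcal N$, where $\mathcal N$ is generated by all these cones. For $D\in\Ch(\cR)$, let $D(k)$ be obtained by adding $k$ to all parameters. Filtering by degree shows that the cone of $D\to D(k)$ lies in $\mathcal N$. For every $C\in\Ch(\cR)$ we have an equality of morphism complexes
$$\colim_k\Hom_{\Ch(\cR)}(C,D(k))=\Hom_{\Ch(\cO)}(C,D).$$
The right hand side is acyclic for $C\in\mathcal N$. So the ind-object $(D(k))_k$ is the localisation of $D$ away from $\mathcal N$, and the left hand side computes morphisms in the quotient. This proves full faithfulness. Every bounded complex over $\cO$ lifts to $\cR$, by choosing parameters that increase fast enough along the differential.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
By Lemma \ref{lem:rees}, the class $\alpha$ comes from $K_*(\cQ_r)$ for some $r\geq1$. Form $W$ with this $r$.

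For $M(j)\in\cR_r$, define the labelled complex
$$\tr_m(M(j))=\bigoplus_sM_s\otimes C^{\mathrm{cell}}_*\big(Z_m(x_s,j)\times T_m\big).$$
Explicitly, its indices are the triples $(s,\sigma,\tau)$ with $\sigma$ a cell of $Z_m(x_s,j)$. Such an index has degree $\dim\sigma$, label $(\sigma,\tau)$, and the data $(x_s,z_s,t_s,M_s)$. This complex is $1$-small.

A morphism $\varphi\colon M(i)\to M'(j)$ gives the map with entry $\varphi^s_{s'}$ from $(s,\sigma,\tau)$ to $(s',\sigma,\tau)$. By \eqref{eq:inclusion} this is a $0$-controlled chain map, and it depends functorially on $\varphi$. Taking total complexes gives a dg functor
$$\tr\colon\Ch(\cR_r)\longrightarrow\cL(W).$$

The inclusion $Z_m(x,0)\subseteq Z_m(x,j)$ has the homotopy inverse $H^x_1$, and both homotopies are given by $H^x$ on $[0,1]$. On cellular chains, an entry from $\sigma$ to $\sigma'$ of one of these maps can be non-zero only if $\sigma'$ meets $H^x(\overline\sigma\times[0,1])$. So these maps are $1$-controlled, and $\tr(M(0))\to\tr(M(j))$ is a homotopy equivalence in $\cL(W)$. Hence $\tr$ descends to $\cQ_r$.

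Consider the composite
$$\cQ_r\xrightarrow{\ \tr\ }\cL(W)\longrightarrow\germ m\Ch(\cO).$$
On $\Ch(\cR_r)$, the augmentations of the $Z_m(x,j)$ define a natural transformation from this composite to the functor that forgets $j$ and multiplies with $T_m$. It is an equivalence, because the $Z_m(x,j)$ are contractible. The contractions can be chosen equivariantly, as $G$ acts freely on $X$. By the universal property of the Verdier quotient, the two functors are also equivalent on $\cQ_r$.

So the composite sends a lift of $\alpha$ to the germ of $(T_m\cdot\alpha)_m$ under \eqref{eq:germs}. By Proposition \ref{prop:trivial}, this germ is zero.
\end{proof}

\section{Residually Finite Groups}\label{sec:rf}

A finite group is \emph{hyperelementary} if it has a cyclic normal subgroup of prime power index. This property passes to subgroups and quotients. Such a group is solvable, and it has non-cyclic Sylow subgroups for at most one prime.

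\begin{proposition}\label{prop:induction}
Consider the group setting.
\begin{enumerate}
\item If $\cF$ contains every subgroup whose image in each finite quotient of $G$ is hyperelementary, then $K_*(\cO)=0$.
\item If $\cF$ contains every subgroup whose image in each finite quotient of $G$ is cyclic, then $K_*(\cO)\otimes\Q=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal H$ be the class of hyperelementary groups in the first case and of finite cyclic groups in the second. Let $Q_m$ be the quotient of $G$ by the intersection of all subgroups of index at most $m$. These groups are finite, and every finite quotient of $G$ is a quotient of almost all of them.

For any choice of subgroups $H_m\subseteq Q_m$ in $\mathcal H$, the sets $T_m=Q_m/H_m$ satisfy $(\ast)$. Indeed, the subsets of a given ball generate only finitely many subgroups. Any of these that is not in $\cF$ has image outside $\mathcal H$ in almost all $Q_m$, and then it fixes no point of $T_m$.

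Let $\alpha\in K_*(\cO)$. Since the $H_m$ were arbitrary, Theorem \ref{thm:vanishing} shows that some $Q=Q_m$ satisfies
\begin{equation}\label{eq:killed}
(Q/H)\cdot\alpha=0\qquad\text{for all subgroups $H\subseteq Q$ in $\mathcal H$.}
\end{equation}

Let $\Sw(Q)$ be the Grothendieck ring of $\Z[Q]$-lattices with respect to exact sequences. The tensor product gives a bilinear pairing $\Sw(Q)\times K_*(\cO)\to K_*(\cO)$ in which $1$ acts as the identity \cite[Sections 5 and 6]{BL2}. The reindexing $(s,\tau)\mapsto(s,x_s\tau)$ identifies the action of a permutation lattice $\Z[T]$ with $\alpha\mapsto T\cdot\alpha$.

Put $e=1$ in the first case and $e=|Q|$ in the second. By the induction theorems of Solomon and Artin \cite[Theorems 8.10 and 5.21]{I}, there is an integral combination $u$ of the lattices $\Z[Q/H]$, $H\in\mathcal H$, with the same character as $e$. The kernel of the character map on $\Sw(Q)$ has square zero \cite{Sw}. Therefore $e^2=2eu-u^2$. The right hand side is again an integral combination of such $\Z[Q/H]$, because $\mathcal H$ is closed under subgroups. Now \eqref{eq:killed} gives $e^2\alpha=0$.
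\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
All hypotheses pass to subgroups, and \eqref{eq:FJ} is the colimit of the assembly maps of the finitely generated subgroups \cite{BEL}. So let $G$ be finitely generated, and let $\cF$ be its family of virtually solvable subgroups. These satisfy the Farrell--Jones conjecture with coefficients \cite{We}. By the transitivity principle \cite[Theorem 2.9]{LR}, we may replace $\VCyc$ by $\cF$ in \eqref{eq:FJ}. By Lemma \ref{lem:obstruction}, it remains to check the hypotheses of Proposition \ref{prop:induction}.

If $G$ is residually finite, then a subgroup with cyclic image in every finite quotient is abelian. This proves Part 1. For the other parts, let $H\subseteq G$ have hyperelementary image in every finite quotient.

In Part 2 we have $G\subseteq GL_n(A)$ for a finitely generated domain $A$. The maximal ideals $\mathfrak m$ of $A$ have finite residue fields and intersect in zero. The image of $H$ in each $GL_n(A/\mathfrak m)$ is solvable. By Zassenhaus' theorem \cite[Chapter 3]{Wf}, its derived length is bounded in terms of $n$ alone. Hence $H$ is solvable.

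In Part 3, choose a normal subgroup $G_0$ of finite index that is residually $p$ and residually $q$, with $p\neq q$. Suppose that two elements of $H\cap G_0$ do not commute. They then fail to commute in a finite $p$-group $G_0/N_p$ and in a finite $q$-group $G_0/N_q$. After intersecting conjugates, we may assume that $N_p$ and $N_q$ are normal in $G$. The image of $H\cap G_0$ in $G/(N_p\cap N_q)$ has non-abelian Sylow subgroups for both primes, a contradiction. So $H$ is virtually abelian. Finally, $\Out(F_n)$ is virtually residually $p$ for every prime $p$ \cite{Pa}.
\end{proof}

\section{Hamming Graphs}\label{sec:hamming}

The bound on the degree entered through the local lemma in Lemma \ref{lem:ties}. We finish by showing that it cannot be dropped. The example rests on the fact that, in characteristic two, a sum of commuting idempotents is idempotent.

\begin{proof}[Proof of Theorem \ref{thm:B}]
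Let $Y_N=(\Z/3)^N$, with the word metric for the standard generators $g_1,\dots,g_N$. The non-trivial elements of the diagonal subgroup $D\cong\Z/3$ move every point by distance $N$. Let $X$ be the coarse disjoint union of the graphs $X_N=Y_N/D$, $N\geq3$. Each $g_i+g_i^{-1}$ is idempotent over $\F_2$, and hence so is
$$e_N=\sum_{i=1}^N(g_i+g_i^{-1})\in\F_2[Y_N].$$
Acting on the spaces $\F_2[X_N]$, these elements define an idempotent $e$ of propagation one, and so a class $[e]\in K_0(\cC^{\lf}(X;\cA))$.

Suppose that $[e]$ lies in the image of \eqref{eq:coarse}. We use the categories and exact sequences of \cite[Sections 2 and 3]{Z1}. For some $d$, the class $[e]$ vanishes in $K_0(\cO^{\lf}(P_d(X);\cA))$. The covers $Y_N\to X_N$ are isometric on balls whose radii tend to infinity. So, as in \cite[Section 4]{Z1}, there is a lifting functor
$$\cO^{\lf}(P_d(X);\cA)\longrightarrow\germ N\cO_D(P_d(Y_N);\cA).$$
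For large $N$, it replaces an index by its three lifts and lets each matrix entry act between nearby lifts. It sends $e$ to $(e_N)_N$. Thus, for almost all $N$, the class of the $\F_2[D]$-module $e_N\F_2[Y_N]$ lies in the image of
$$H_0^D(P_d(Y_N);\cA)\longrightarrow K_0(\F_2[D]).$$
For $N>d$ the action on $P_d(Y_N)$ is free, and the negative $K$-groups of $\F_2$ vanish. By the Atiyah--Hirzebruch spectral sequence, the image is generated by the free module. So the three characters of $D$ occur in $e_N\F_4[Y_N]$ with equal multiplicities $m_0=m_1=m_2$.

On the other hand, the characters of $Y_N$ over $\F_4$ are indexed by $a\in(\Z/3)^N$. The element $e_N$ acts on such a character by the number of non-zero coordinates of $a$, modulo $2$. So $m_j$ counts the vectors with an odd number of non-zero coordinates and with coordinate sum $j$. For a primitive complex cube root of unity $\omega$ we get
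$$m_0+m_1\omega+m_2\omega^2=\frac{(1+\omega+\omega^2)^N-(1-\omega-\omega^2)^N}2=-2^{N-1}\neq0.$$
This contradicts $m_0=m_1=m_2$.
\end{proof}

\end{document}
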